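\documentclass[12pt,a4paper]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsfonts,enumerate}
\usepackage{mathtools}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{examples}[theorem]{Examples}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[The critical dimension for Avila's criterion]{Regular quasi-periodic operators and the critical dimension for Avila's spectral criterion}
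\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H$ be an analytic quasi-periodic operator on $\ell^2(\Z^d)$. Consider its complexified Lyapunov exponent $L_H$, the logarithm of the Fuglede--Kadison determinant of the operator obtained by making the phase and the quasi-momentum imaginary. For one-frequency Schr\"odinger operators on $\Z$, a theorem of Avila says that $H$ is invertible if and only if $L_H$ is affine near the origin.
We prove that this criterion holds on $\Z^2$ for every badly approximable $2\times 2$ frequency matrix. In particular, it holds for Schr\"odinger operators with such frequencies at all couplings.
We also show that it fails on $\Z^d$ for every $d\geq 3$ and every badly approximable diagonal frequency matrix, for a self-adjoint operator with exponentially decaying hopping.
In these dimensions the criterion is restored if the density of singular values below $e^{-s}$ is $o(s^{-d/2})$, and $o$ cannot be replaced by $O$.
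\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

Consider integers $b,d\geq 1$ and a real $b\times d$ matrix $\Omega$, called the \emph{frequency matrix}. A \emph{quasi-periodic operator} is a family $H=(H_x)_{x\in\T^b}$ of operators on $\ell^2(\Z^d)$ of the form
\begin{equation}\label{e:H}
(H_x\psi)(n)=\sum_{k\in\Z^d}a_k(x+\Omega n)\,\psi(n+k),
\end{equation}
where $\T=\R/\Z$. It is \emph{analytic} if the functions $a_k$ extend holomorphically to a common strip, on which they decay exponentially with $k$. It is \emph{invertible} if every $H_x$ is invertible.

Put $D\coloneqq b+d$ and $e(t)\coloneqq e^{2\pi i t}$. For $w=(w',w'')\in\C^b\times\C^d$ with small imaginary part, let $H(w)$ be the operator with coefficients $e(k\cdot w'')\,a_k(\cdot+w')$. Let $\tau$ denote the trace per unit volume. The \emph{complexified Lyapunov exponent} of $H$ is the function
\[
L_H(y)\coloneqq \tau\big(\log|H(iy)|\big)\in[-\infty,\infty),
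\]
defined for small $y\in\R^D$. If $H$ is self-adjoint, then $L_{H-E}(0)$ is the logarithmic potential of the density of states at $E$.

\begin{definition}\label{d:regular}
An analytic quasi-periodic operator $H$ is said to be \emph{regular} if $L_H$ is finite and affine in a neighborhood of $0\in\R^D$.
\end{definition}

Invertible operators are regular (Proposition~\ref{p:easy}), and two classical theorems give the converse in special cases.
When $\Omega=0$ and $H$ is a Laurent polynomial, $L_H$ is the Ronkin function, and it is affine precisely off the amoeba (see \cite{PR}).
When $b=d=1$, $\Omega$ is irrational and $H$ is a Schr\"odinger operator, one has
\[
L_{H-E}(y',y'')=\max\big(L(E,y'),\,2\pi|y''|\big),
\]
where $L(E,y')$ is the Lyapunov exponent of the complexified Schr\"odinger cocycle (cf.\ \cite{Den}). Regularity of $H-E$ then means that $L(E,\cdot)$ is positive and affine near $0$. Avila \cite[Theorem~6]{Avila} proved that this is equivalent to uniform hyperbolicity, hence, by Johnson's theorem \cite{Johnson}, to invertibility of $H-E$. This result is one of the foundations of his global theory. It was extended to one-frequency cocycles of any size by Avila, Jitomirskaya and Sadel \cite{AJS}. See \cite{GJYZ,LWYZ} for further developments on the lattice $\Z$.

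We say that \emph{Avila's criterion holds} for $\Omega$ if every regular analytic operator with frequency matrix $\Omega$ is invertible. The proofs just mentioned rely on finite-dimensional transfer matrices, which do not exist when $d\geq 2$. To our knowledge, it was open whether the criterion survives in any higher dimension with as many phases as space variables. We answer this question for frequencies of bounded type: the critical dimension is two.

Recall that a $d\times d$ matrix $\Omega$ is \emph{badly approximable} if there is $c>0$ such that
\begin{equation}\label{e:BA}
\dist(\Omega n,\Z^d)\geq c/|n|\qquad\text{for all } n\in\Z^d\setminus\{0\}.
\end{equation}
These matrices form a null set of full Hausdorff dimension \cite{Schmidt}. A diagonal matrix is badly approximable exactly when its diagonal entries have bounded partial quotients, for example when they are quadratic irrationals.

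\begin{theorem}[Avila's criterion on $\Z^2$]\label{t:two}
Let $b=d=2$ and let $\Omega$ be badly approximable. Then an analytic quasi-periodic operator is invertible if and only if it is regular. In this case its inverse is analytic.
\end{theorem}

The proof rests on two estimates.
One is a Nash inequality (Proposition~\ref{p:nash}). Sobolev inequalities on noncommutative tori hold with the dimension $b+d$ \cite{XXY}, but the large sieve shows that \eqref{e:BA} lowers this dimension to $d$.
The other (Lemma~\ref{l:energy}) bounds the Dirichlet energy of a resolvent of $H^*H$ by the Laplacian of a regularization of $L_H$.
A maximum principle combines the two. It shows that the fundamental solution $H^{-1}$, a priori only an unbounded operator with integrable logarithm, is integrable. Its Fourier coefficients must then decay exponentially.

The theorem applies to the operators
\begin{equation}\label{e:schr}
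(H_x\psi)(n)=\sum_{|k_1|+|k_2|=1}\psi(n+k)+V(x+\Omega n)\psi(n),\qquad n\in\Z^2,\ x\in\T^2,
\end{equation}
with no restriction on the size of $V$. By contrast, the multiscale analysis of such operators \cite{BGS,Bourgain,JLS} requires a large coupling.

\begin{corollary}\label{c:schr}
Let $\Omega$ be a badly approximable $2\times2$ matrix, let $V\colon\T^2\to\R$ be real-analytic, and let $H$ be given by \eqref{e:schr}. For $E\in\R$, the following conditions are equivalent:
\begin{enumerate}[{\rm (a)}]
\item $E$ lies in the spectrum of no $H_x$;
\item $L_{H-E}$ is finite and constant near $0\in\R^4$;
\item $L_{H-E}$ is finite and constant near $0$ on each of the four coordinate axes.
\end{enumerate}
\end{corollary}

Let $\mu_X$ denote the spectral distribution of $|X|$ with respect to $\tau$, and set
\[
t_H(s,y)\coloneqq\mu_{H(iy)}\big([0,e^{-s}]\big).
\]
This is the density of singular values of $H(iy)$ below $e^{-s}$.

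\begin{theorem}[Failure of the criterion for $d\geq3$]\label{t:three}
Let $b=d\geq 3$, let $\Omega$ be diagonal and badly approximable, and let $\delta>0$. Then there is a self-adjoint quasi-periodic operator $H\geq0$, analytic on the strip of width $\delta$, such that:
\begin{enumerate}[{\rm (1)}]
\item $H$ is not invertible;
\item $L_H$ is finite and constant on $(-\delta,\delta)^D$;
\item $t_H(s,y)=O(s^{-d/2})$ as $s\to\infty$, uniformly for $y\in(-\delta,\delta)^D$.
\end{enumerate}
\end{theorem}

The decay in (3) is the fastest possible. To state this for arbitrary frequencies, put
\[
N(\rho)\coloneqq\#\{n\in\Z^d: |n|\leq\rho,\ \dist(\Omega n,\Z^b)\leq 1/\rho\},
\]
where we use supremum norms. We say that $\Omega$ has \emph{arithmetic dimension at most} $\nu$ if $\rho^bN(\rho)=O(\rho^\nu)$ for $\rho\geq1$. This always holds with $\nu=b+d$, and it holds with $\nu=d$ under \eqref{e:BA}.

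\begin{theorem}[The criterion in arbitrary dimension]\label{t:general}
Suppose that $\Omega$ has arithmetic dimension at most $\nu$, where $\nu\geq2$. Let $H$ be an analytic quasi-periodic operator. If $\nu>2$, assume that $t_H(s,y)=o(s^{-\nu/2})$ as $s\to\infty$, uniformly for $y$ near $0$. Then the following conditions are equivalent:
\begin{enumerate}[{\rm (a)}]
\item $H$ is regular;
\item $H$ is invertible;
\item $H$ has an analytic inverse.
\end{enumerate}
\end{theorem}

The use of the Ronkin function to locate spectra in higher dimension has also been advocated in non-Hermitian band theory \cite{WSW}. Our counterexample is built from Rieffel's equivalence bimodule between rotation algebras \cite{Rieffel}. Gaussian vectors in this bimodule were used to construct projections by Boca \cite{Boca} and Luef \cite{Luef}. We need idempotents that are entire, nested, and of controlled growth, and we obtain them from a dual Gaussian window of the kind used by Gr\"ochenig and Lyubarskii \cite{GL}.

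Section~\ref{s:background} fixes notation and recalls the properties of determinants that we use. The Nash inequality is established in Section~\ref{s:nash}, and the maximum principle in Section~\ref{s:decay}. Section~\ref{s:proof} deduces Theorems~\ref{t:two} and~\ref{t:general} and Corollary~\ref{c:schr}. Section~\ref{s:idem} constructs the idempotents and proves Theorem~\ref{t:three}. The last section contains two applications and lists the cases that we leave open.

\section{Background and preliminary results}\label{s:background}

\subsection{The algebra of quasi-periodic operators}
For $m=(l,k)\in\Z^b\times\Z^d=\Z^D$, define a unitary family $U^m$ by
\[
(U^m_x\psi)(n)\coloneqq e\big(l\cdot(x+\Omega n)\big)\,\psi(n+k).
\]
These families generate a von Neumann algebra $\MM\cong L^\infty(\T^b)\rtimes\Z^d$ acting on $L^2(\T^b;\ell^2(\Z^d))$. It carries the faithful normal tracial state
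\[
\tau(X)\coloneqq\int_{\T^b}X_x(0,0)\,dx .
\]
We write $\|X\|$ for the operator norm and $\|X\|_p\coloneqq\tau(|X|^p)^{1/p}$. The $U^m$ form an orthonormal basis of $L^2(\MM)$. An element $X\in L^1(\MM)$ is determined by its \emph{Fourier coefficients} $\widehat X(m)\coloneqq\tau((U^m)^*X)$, and $|\widehat X(m)|\leq\|X\|_1$.

The group $\R^D$ acts on $\MM$ by the trace-preserving automorphisms $\alpha_u(U^m)=e(m\cdot u)U^m$. We set
\[
\|\nabla X\|_2^2\coloneqq 4\pi^2\sum_{m\in\Z^D}|m|_2^2\,|\widehat X(m)|^2,
\]
where $|\cdot|_2$ is the Euclidean norm. If $u\mapsto\alpha_u(X)$ is smooth, this equals $\sum_j\|\partial_{u_j}\alpha_u(X)\|_2^2$.

\subsection{Analytic operators}
For $H$ as in \eqref{e:H} and $\delta>0$, put
\[
\|H\|_{(\delta)}\coloneqq\sum_{k\in\Z^d}e^{2\pi\delta(|k_1|+\dots+|k_d|)}\sup_{|\im z|<\delta}|a_k(z)| .
\]
We say that $H$ is \emph{analytic on the strip of width $\delta$} if the $a_k$ are holomorphic there and this norm is finite. The norm is submultiplicative and invariant under taking adjoints. An element of $\MM$ is analytic on some strip if and only if its Fourier coefficients decay exponentially.

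For $|\im w|<\delta$ we have $H(w)=\sum_m\widehat H(m)\,e(m\cdot w)\,U^m$. This is a holomorphic $\MM$-valued function of $w$, and
\[
\|H(w)\|\leq\|H\|_{(\delta)},\qquad H(w+u)=\alpha_u(H(w))\quad(u\in\R^D),\qquad H^*(w)=H(\bar w)^*.
\]
The map $H\mapsto H(w)$ is a trace-preserving algebra homomorphism. Since $x\mapsto H_x$ is norm continuous, $H$ is invertible in the sense of the Introduction if and only if it is invertible in $\MM$.

\subsection{Determinants}
The \emph{Fuglede--Kadison determinant} of $X\in\MM$ is defined by
\[
\log\det X\coloneqq\int\log\sigma\,d\mu_X(\sigma),
\]
so that $L_H(y)=\log\det H(iy)$. We use the following standard facts (see \cite{FK,FaK}).
\begin{enumerate}[{\rm (d-1)}]
\item The determinant is multiplicative and upper semicontinuous in norm, and $\mu_{X^*}=\mu_X$.
\item One has $\log\det e^X=\re\tau(X)$.
\item For $\kappa>0$, one has $\mu_{XY}([0,\kappa^2])\leq\mu_X([0,\kappa])+\mu_Y([0,\kappa])$.
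\item Let $P\in\MM$ be an idempotent. The orthogonal projection onto $\ker P$ has trace $1-\tau(P)$. Consequently, if $\|X\xi\|\geq\kappa\|\xi\|$ on $\ker P$, then $\mu_X([0,\kappa))\leq\tau(P)$. If $X\xi=\xi$ on $\ker P$, then $\mu_X((1,\infty))\leq\tau(P)$.
\end{enumerate}

\begin{proposition}\label{p:easy}
An invertible analytic quasi-periodic operator is regular.
\end{proposition}
\begin{proof}
For $w$ near $0$ we can write $H(w)=He^{X(w)}$ with $X$ holomorphic. By (d-1) and (d-2), the function $\log\det H(w)$ is finite and pluriharmonic there. It depends only on $\im w$, so it is affine.
\end{proof}

\subsection{Arithmetic dimension}
\begin{examples}\label{ex:dim}
\leavevmode
\begin{enumerate}[{\rm (1)}]
\item Since $N(\rho)=O(\rho^d)$, every $\Omega$ has arithmetic dimension at most $b+d$. In particular, the case $\nu=2$ of Theorem~\ref{t:general} covers $b=d=1$ with any frequency.
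\item Suppose that $\dist(\Omega n,\Z^b)\geq c/|n|$ for all $n\neq0$. Two distinct points $n,n'$ counted by $N(\rho)$ satisfy $c/|n-n'|\leq2/\rho$. These points therefore form a $(c\rho/2)$-separated subset of a cube of side $2\rho$. Hence $N$ is bounded and the arithmetic dimension is at most $b$. This applies to badly approximable square matrices.
\item Almost every $d\times d$ matrix satisfies $\dist(\Omega n,\Z^d)\geq c_\varepsilon|n|^{-1-\varepsilon}$ for all $\varepsilon>0$. The same argument gives $N(\rho)=O(\rho^{d\varepsilon})$, so the arithmetic dimension is at most $\nu$ for every $\nu>d$.
\end{enumerate}
\end{examples}

\section{A Nash inequality for quasi-periodic operators}\label{s:nash}

In this section, constants depend only on $b$, $d$, $\Omega$ and $\nu$.

\subsection{The large sieve}
\begin{lemma}\label{l:sieve}
Let $\rho\geq1$ and let $X\in\MM$ satisfy $\widehat X(m)=0$ for $|m|>\rho$. Then
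\[
\|X\|^2\leq C\rho^bN(\rho)\,\|X\|_2^2 .
\]
\end{lemma}
\begin{proof}
Divide $\T^b$ into cubes $I$ of side $\ell\coloneqq1/\lceil\rho\rceil$. Let $a$ be a trigonometric polynomial of degree at most $\rho$ in each variable. The one-dimensional Sobolev inequality, applied in each variable, gives
\[
\sup_I|a|^2\leq C\sum_{\eta\in\{0,1\}^b}\ell^{\,2(\eta_1+\dots+\eta_b)-b}\int_I|\partial^\eta a|^2 .
\]
Summing over $I$ and using Parseval's identity, we get $\sum_I\sup_I|a|^2\leq C\rho^b\|a\|_{L^2}^2$.

Now divide $\Z^d$ into cubes $B$ with $\lfloor\rho\rfloor+1$ points on each side. Fix $x\in\T^b$. If $n,n'\in B$ and both $x+\Omega n$ and $x+\Omega n'$ lie in $I$, then $n-n'$ is counted by $N(\rho)$. Thus each $I$ contains $x+\Omega n$ for at most $N(\rho)$ values of $n\in B$. The coefficients $a_k$ of $X$ are trigonometric polynomials as above, and $\sum_k\|a_k\|_{L^2}^2=\|X\|_2^2$. Therefore the Hilbert--Schmidt norm of $1_BX_x$ satisfies
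\[
\|1_BX_x\|_{\rm HS}^2=\sum_k\sum_{n\in B}|a_k(x+\Omega n)|^2\leq C\rho^bN(\rho)\|X\|_2^2 .
\]
Since $a_k=0$ for $|k|>\rho$, the vector $1_BX_x\psi$ depends only on the restriction of $\psi$ to the $\rho$-neighborhood of $B$. Each site belongs to at most $3^d$ of these neighborhoods. Summing $\|1_BX_x\psi\|^2$ over $B$ proves the lemma.
\end{proof}

\subsection{The energy of an approximate projection}
The next argument follows Nash's classical one.

\begin{proposition}\label{p:nash}
Suppose that $\Omega$ has arithmetic dimension at most $\nu$. There is $c_0>0$ with the following property. If $a\in\MM$ is a positive element with $0<\tau(a)\leq c_0$ and $\tau(a^2)\geq\tau(a)/4$, then
\[
\|\nabla a\|_2^2\geq c_0\,\tau(a)^{1-2/\nu}.
\]
\end{proposition}
\begin{proof}
For $\rho\geq1$, put $a_\rho\coloneqq\sum_{|m|\leq\rho}\widehat a(m)U^m$. Lemma~\ref{l:sieve} gives $\|a_\rho\|^2\leq C_1\rho^\nu\|a_\rho\|_2^2$. Since
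\[
\|a_\rho\|_2^2=\tau(a\,a_\rho^*)\leq\tau(a)\|a_\rho\|,
\]
we obtain $\|a_\rho\|_2^2\leq C_1\rho^\nu\tau(a)^2$. We also have $\|a-a_\rho\|_2^2\leq\rho^{-2}\|\nabla a\|_2^2$. Hence
\[
\tfrac14\tau(a)\leq\tau(a^2)\leq C_1\rho^\nu\tau(a)^2+\rho^{-2}\|\nabla a\|_2^2 .
\]
Take $\rho\coloneqq(8C_1\tau(a))^{-1/\nu}$, which is at least $1$ if $c_0$ is small enough. This yields $\|\nabla a\|_2^2\geq\rho^2\tau(a)/8$, which is the stated bound.
\end{proof}

\section{Decay of the fundamental solution}\label{s:decay}

\subsection{The regularized exponent}
Let $H$ be analytic. For $s\in\R$ and $w=u+iy$, put $\lambda\coloneqq e^{-s}$ and
\[
R\coloneqq\big(H(w)^*H(w)+\lambda^2\big)^{-1},\qquad R'\coloneqq\big(H(w)H(w)^*+\lambda^2\big)^{-1},\qquad a\coloneqq\lambda^2R .
\]
Thus $0\leq a\leq1$. In the formulas below we abbreviate $H(w)$ to $H$ and write $H_j\coloneqq\partial H/\partial w_j$. We also set
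\[
Z_j\coloneqq\lambda R'^{1/2}H_jR^{1/2},\qquad \Lambda(s,y)\coloneqq\tau\big(\log(H^*H+\lambda^2)\big).
\]
The function $\Lambda$ is smooth and does not depend on $u$. We denote by $\Delta$ the Laplacian in $y$. The computation of $\Delta\Lambda$ below is familiar from the theory of Brown measures (cf.\ \cite{HS}).

\begin{lemma}\label{l:energy}
The function $\Lambda$ is convex in $y$, and
\begin{equation}\label{e:energy}
\|\nabla a\|_2^2\leq4\sum_{j=1}^D\|Z_j\|_2^2=\Delta\Lambda .
\end{equation}
\end{lemma}
\begin{proof}
We have $RH^*=H^*R'$ and $1-HRH^*=\lambda^2R'$. Differentiation gives $\partial_{w_j}\Lambda=\tau(RH^*H_j)$ and
\begin{equation}\label{e:dbar}
\partial_{\bar w_j}(RH^*)=RH_j^*-RH_j^*HRH^*=\lambda^2RH_j^*R' .
\end{equation}
Hence
\[
\tfrac14\partial_{y_j}^2\Lambda=\partial_{\bar w_j}\partial_{w_j}\Lambda=\lambda^2\tau(RH_j^*R'H_j)=\|Z_j\|_2^2 .
\]
This is the equality in \eqref{e:energy}. The same computation in an arbitrary direction proves convexity.

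Next, $a(w+u)=\alpha_u(a(w))$ for real $u$, and
\[
\partial_{u_j}a=-\lambda^2R\,(H^*H_j+H_j^*H)\,R .
\]
The two terms are adjoint to each other, and
\[
\lambda^2RH^*H_jR=(H^*R'^{1/2})\,Z_j\,(\lambda R^{1/2}).
\]
The outer factors are contractions. Therefore $\|\partial_{u_j}a\|_2\leq2\|Z_j\|_2$.
\end{proof}

For the rest of this section, assume that $H$ is regular. Let $B_r\subset\R^D$ be the closed Euclidean ball of radius $r$ about $0$. Choose $r>0$ such that $L_H$ is defined, finite and affine on a neighborhood of $B_{2r}$, and put
\begin{equation}\label{e:G}
G(s,y)\coloneqq\Lambda(s,y)-2L_H(y)=\int\log\big(1+e^{-2s}\sigma^{-2}\big)\,d\mu_{H(iy)}(\sigma).
\end{equation}
This function is smooth and positive. Since $L_H$ is affine, we have $\Delta G=\Delta\Lambda$. Differentiating in $s$ gives
\begin{equation}\label{e:ds}
\partial_sG=-2\tau(a),\qquad\partial_s^2G=4\tau(a-a^2).
\end{equation}
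From \eqref{e:G} we also get
\begin{equation}\label{e:compare}
\tau(a)\leq G(s,y),\qquad t_H(s,y)\log2\leq G(s,y).
\end{equation}

\begin{lemma}\label{l:apriori}
One has $\sup_{B_{2r}}G(s,\cdot)\to0$ as $s\to\infty$. If $\nu>2$ and $t_H(s,y)=o(s^{-\nu/2})$ uniformly on $B_{2r}$, then $\sup_{B_{2r}}G(s,\cdot)=o(s^{1-\nu/2})$.
\end{lemma}
\begin{proof}
For each $y$, the function $G(s,y)$ decreases to $0$ by dominated convergence. The first assertion follows from Dini's theorem. For the second, integration by parts gives
\[
G(s,y)=\int_\R\frac{2e^{2(v-s)}}{1+e^{2(v-s)}}\,t_H(v,y)\,dv\leq e^{-s}+2\int_{s/2}^\infty t_H(v,y)\,dv .\qedhere
\]
\end{proof}

\subsection{A maximum principle}
\begin{proposition}\label{p:max}
Suppose that $\Omega$ has arithmetic dimension at most $\nu\geq2$, and that $\sup_{B_{2r}}G(s,\cdot)=o(s^{1-\nu/2})$. Then there are $K$ and $s_0$ such that
\begin{equation}\label{e:exp}
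G(s,y)\leq Ke^{-3s/2}\qquad\text{for all } s\geq s_0 \text{ and } y\in B_r .
\end{equation}
\end{proposition}
\begin{proof}
Put $\beta\coloneqq\nu/2-1\geq0$ and fix an even integer $q\geq\nu$. Let $y_0\in B_r$. On the ball $y_0+B_r$, consider the function
\[
\varphi(y)\coloneqq\big(|y-y_0|_2/r\big)^q .
\]
It takes values in $[0,1]$ and satisfies
\[
\Delta\varphi=C_2\,\varphi^{1-2/q}\leq C_2\,\varphi^{1-2/\nu},\qquad C_2\coloneqq q(q+D-2)r^{-2},
\]
with the convention $\varphi^0=1$. Let $c_0$ be as in Proposition~\ref{p:nash}. Choose $0<\varepsilon\leq c_0$ so small that
\begin{equation}\label{e:eps}
C_2\varepsilon<c_0\quad\text{if }\nu=2,\qquad\qquad C_2\varepsilon\leq c_0(\beta\varepsilon/2)^{1-2/\nu}\quad\text{if }\nu>2 .
\end{equation}
Then choose $s_0\geq\beta+1$ such that $G<\varepsilon s^{-\beta}$ on $[s_0,\infty)\times B_{2r}$. Put $K\coloneqq\varepsilon e^{3s_0/2}$ and
\[
W(s,y)\coloneqq\varepsilon s^{-\beta}\varphi(y)+Ke^{-3s/2}.
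\]
The constants do not depend on $y_0$, and $\varphi(y_0)=0$. It therefore suffices to show that $G\leq W$ on $[s_0,\infty)\times(y_0+B_r)$.

Suppose that this fails. We have $G<W$ when $s=s_0$ and when $|y-y_0|_2=r$, and $G\to0$ uniformly as $s\to\infty$. Hence $G-W$ attains a positive maximum at an interior point $(s,y)$. At this point,
\begin{equation}\label{e:touch}
\partial_sG=\partial_sW,\qquad\partial_s^2G\leq\partial_s^2W,\qquad\Delta G\leq\Delta W\leq C_2\,\varepsilon s^{-\beta}\varphi^{1-2/\nu}.
\end{equation}
Since $s\geq\beta+1$, we have $\partial_s^2W\leq-\frac32\partial_sW$. By \eqref{e:ds}, it follows that $4\tau(a-a^2)\leq3\tau(a)$, that is, $\tau(a^2)\geq\tau(a)/4$. Moreover, $0<\tau(a)\leq G<\varepsilon\leq c_0$ by \eqref{e:compare}. Proposition~\ref{p:nash} and Lemma~\ref{l:energy} now give
\begin{equation}\label{e:lower}
\Delta G\geq c_0\,\tau(a)^{1-2/\nu}.
\end{equation}

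If $\nu=2$, then \eqref{e:touch} and \eqref{e:lower} yield $c_0\leq C_2\varepsilon$, contrary to \eqref{e:eps}.

If $\nu>2$, we use that
\[
\tau(a)=-\tfrac12\partial_sW>\tfrac12\beta\varepsilon s^{-\beta-1}\varphi .
\]
Since $(\beta+1)(1-2/\nu)=\beta$, inequality \eqref{e:lower} gives
\[
\Delta G>c_0(\beta\varepsilon/2)^{1-2/\nu}s^{-\beta}\varphi^{1-2/\nu}.
\]
This again contradicts \eqref{e:touch} and \eqref{e:eps}.
\end{proof}

\subsection{From integrability to analyticity}
\begin{proposition}\label{p:analytic}
If \eqref{e:exp} holds, then $H$ has an analytic inverse.
\end{proposition}
\begin{proof}
Let $w=u+iy$ with $y\in B_r$. Since $L_H(y)$ is finite, $H(w)$ has an inverse $X(w)$ among the operators affiliated with $\MM$. By \eqref{e:compare} and \eqref{e:exp},
\[
\|X(w)\|_1=\int_\R e^s\,t_H(s,y)\,ds\leq C_3,
\]
where $C_3$ does not depend on $w$.

Consider the smooth bounded approximations $X_s(w)\coloneqq RH^*=(1-a)X(w)$. They satisfy $\|X_s(w)\|_1\leq C_3$. By dominated convergence, $X_s(w)\to X(w)$ in $L^1(\MM)$ as $s\to\infty$. Formula \eqref{e:dbar} can be written as
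\[
\partial_{\bar w_j}X_s=e^s\,a^{1/2}\,Z_j^*\,(\lambda R'^{1/2}),
\]
and the last factor is a contraction. H\"older's inequality, \eqref{e:energy} and \eqref{e:compare} give
\[
\|\partial_{\bar w_j}X_s\|_1\leq e^s\,G^{1/2}(\Delta G)^{1/2}.
\]
Let $\chi\geq0$ be a smooth function with compact support in the interior of $B_r$. Then
\[
\int\chi\,\Delta G\,dy=\int G\,\Delta\chi\,dy=O(e^{-3s/2}).
\]
By the Cauchy--Schwarz inequality, we deduce that
\begin{equation}\label{e:CR}
\int\chi(y)\,\|\partial_{\bar w_j}X_s(iy)\|_1\,dy=O(e^{-s/2}).
\end{equation}

For $m\in\Z^D$, let $c_{m,s}(y)$ and $c_m(y)$ be the $m$-th Fourier coefficients of $X_s(iy)$ and $X(iy)$. They are bounded by $C_3$, and $c_{m,s}\to c_m$ pointwise. Since $X_s(u+iy)=\alpha_u(X_s(iy))$, the $m$-th Fourier coefficient of $\partial_{\bar w_j}X_s(iy)$ is
\[
\tfrac i2\,(\partial_{y_j}+2\pi m_j)\,c_{m,s}(y).
\]
Thus \eqref{e:CR} implies that $(\partial_{y_j}+2\pi m_j)c_m=0$ for all $j$, in the sense of distributions. Consequently, there are constants $\gamma_m$ with $c_m(y)=\gamma_me^{-2\pi m\cdot y}$ for almost every $y\in B_r$. The bound $|c_m|\leq C_3$ forces
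\[
|\gamma_m|\leq C_3\,e^{-2\pi r|m|_2}.
\]

It follows that $Y\coloneqq\sum_m\gamma_mU^m$ is analytic, and that $Y(iy)=X(iy)$ for almost every small $y$. For these $y$ we have $H(iy)Y(iy)=Y(iy)H(iy)=1$. Letting $y\to0$, we conclude that $Y$ is the inverse of $H$.
\end{proof}

\section{Proof of Theorems~\ref{t:two} and~\ref{t:general}}\label{s:proof}

\begin{proof}[Proof of Theorem~\ref{t:general}]
The implication (c)$\Rightarrow$(b) is trivial, and (b)$\Rightarrow$(a) is Proposition~\ref{p:easy}. Suppose (a), and choose $r$ as in Section~\ref{s:decay}. If $\nu>2$, take $r$ small enough for the assumption on $t_H$ to hold uniformly on $B_{2r}$. Lemma~\ref{l:apriori} shows that the hypothesis of Proposition~\ref{p:max} is satisfied, both for $\nu=2$ and for $\nu>2$. Hence \eqref{e:exp} holds, and Proposition~\ref{p:analytic} gives (c).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:two}]
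By Examples~\ref{ex:dim}.(2), the matrix $\Omega$ has arithmetic dimension at most $2$. Apply Theorem~\ref{t:general} with $\nu=2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:schr}]
Write $L\coloneqq L_{H-E}$. Since $H-E$ is self-adjoint, we have $(H-E)(-iy)=(H-E)(iy)^*$, so $L$ is even. An even affine function is constant. Thus (a)$\Leftrightarrow$(b) follows from Theorem~\ref{t:two}.

Clearly (b) implies (c). Conversely, $2L$ is the decreasing limit of the functions $\Lambda(s,\cdot)$, so $L$ is convex by Lemma~\ref{l:energy}. Being even and convex, it satisfies $L\geq L(0)$. Under (c), convexity also gives $L\leq L(0)$ on the convex hull of four short segments of the axes centered at $0$. This proves (b).
\end{proof}

\section{Entire idempotents and proof of Theorem~\ref{t:three}}\label{s:idem}

For $\theta\in\R$, let $\OO_\theta$ be the algebra of quasi-periodic operators with $b=d=1$ and frequency $\theta$ that are analytic on every strip. It depends only on $\theta$ modulo $1$. Replacing each coefficient $a_k(x)$ by $a_k(-x)$ identifies $\OO_\theta$ with $\OO_{-\theta}$, preserving the trace and all the norms $\|\cdot\|_{(\delta)}$.

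In the next two lemmas we fix $\theta_*\in(0,1/2)$ and let $\theta\in[\theta_*,1/2]$. The constants depend only on $\theta_*$.

\subsection{A pair of dual windows}
\begin{lemma}\label{l:windows}
There are entire functions $f$ and $g$ such that
\begin{equation}\label{e:gauss}
|f(p+iq)|+|g(p+iq)|\leq Ce^{-p^2+Cq^2}\qquad(p,q\in\R)
\end{equation}
and
\begin{equation}\label{e:biorth}
\int_\R f(v)\,g(v+k)\,e(-lv/\theta)\,dv=\theta\,\delta_{k,0}\,\delta_{l,0}\qquad(k,l\in\Z).
\end{equation}
\end{lemma}
\begin{proof}
Take $f(v)\coloneqq e^{-\pi v^2/\theta}$. Let $\sigma$ be the Weierstrass sigma function of the lattice $\Z[i]$. The function $|\sigma(z)|e^{-\pi|z|^2/2}$ is doubly periodic, hence bounded. The entire function
\[
\Phi(z)\coloneqq\theta\,e^{\pi z^2/(2\theta)}\,\sigma(z)/z
\]
vanishes on $\Z[i]\setminus\{0\}$ and satisfies $\Phi(0)=\theta$ and
\[
|\Phi(x+i\xi)|\leq C\exp\Big(\frac{\pi(1+\theta)x^2-\pi(1-\theta)\xi^2}{2\theta}\Big).
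\]
For $v\in\C$, define
\[
g(v)\coloneqq\frac{e^{\pi v^2/\theta}}{\theta}\int_\R\Phi(x+i\xi)\,e^{-2\pi v(x+i\xi)/\theta}\,d\xi .
\]
By Cauchy's theorem, the integral does not depend on $x\in\R$. For $v=p+iq$, the choice $x=2p/(1+\theta)$ gives
\[
|g(p+iq)|\leq C\exp\Big(-\frac{\pi(1-\theta)}{\theta(1+\theta)}\,p^2+Cq^2\Big).
\]
Since $\theta\leq1/2$, this proves \eqref{e:gauss}.

Taking $x=0$ and applying Fourier inversion, we find that
\[
\int_\R f(v)g(v)\,e^{2\pi vz/\theta}\,dv=\Phi(z)
\]
for imaginary $z$, hence for all $z\in\C$. After the substitution $v\mapsto v-k$, the integral in \eqref{e:biorth} becomes $e(lk/\theta)\,e^{-\pi k^2/\theta}\,\Phi(k-il)$. This proves \eqref{e:biorth}.
\end{proof}

\subsection{Renormalization}
\begin{lemma}\label{l:iota}
There is a non-unital algebra homomorphism $\iota\colon\OO_{1/\theta}\to\OO_\theta$ such that, for all $B\in\OO_{1/\theta}$ and $\delta>0$,
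\[
\tau(\iota(B))=\theta\,\tau(B),\qquad\|\iota(B)\|_{(\delta)}\leq e^{C(1+\delta^2)}\,\|B\|_{(\delta/\theta)} .
\]
\end{lemma}
\begin{proof}
Let $f$ and $g$ be as in Lemma~\ref{l:windows}. For $x\in\R$, consider the bounded operators on $\ell^2(\Z)$ with matrices
\[
F_x(n,j)\coloneqq f(x+n\theta-j),\qquad F'_x(j,n)\coloneqq g(x+n\theta-j).
\]
Poisson summation and \eqref{e:biorth} give $\sum_nf(v+n\theta)\,g(v+n\theta+k)=\delta_{k,0}$ for all $v\in\R$. In other words, $F'_xF_x=1$. It follows that
\[
\iota(B)_x\coloneqq F_x\,B_{-x/\theta}\,F'_x
\]
is linear and multiplicative in $B$. Let $b_k$ be the coefficients of $B$. Since they are $1$-periodic, we have $\iota(B)_x(n,n+h)=a_h(x+n\theta)$, where
\begin{equation}\label{e:ah}
a_h(z)\coloneqq\sum_{j,k\in\Z}f(z-j)\;b_k\Big(\frac{j-z}{\theta}\Big)\;g(z-j+h\theta-k).
\end{equation}
The functions $a_h$ are $1$-periodic.

To estimate them, let $0\leq\re z\leq1$ and $|\im z|<\delta$. Put $p\coloneqq\re z-j$ and $p'\coloneqq p+h\theta-k$. Then $|h|\leq(|p|+|p'|+|k|)/\theta$. We use \eqref{e:gauss} together with the inequality
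\[
-p^2+2\pi\delta|p|/\theta\leq-p^2/2+2\pi^2\delta^2/\theta^2
\]
and its analogue for $p'$. They show that $e^{2\pi\delta|h|}$ times the modulus of the $(j,k)$ term of \eqref{e:ah} is at most
\[
e^{C(1+\delta^2)}\;e^{-j^2/4}\;e^{-(h\theta-j-k)^2/4}\;e^{2\pi\delta|k|/\theta}\sup_{|\im\zeta|<\delta/\theta}|b_k(\zeta)| .
\]
Summing over $h$, then $j$, then $k$, we see that the $a_h$ are entire and obtain the norm estimate.

Finally,
\[
\tau(\iota(B))=\int_0^1a_0(z)\,dz=\sum_k\int_\R f(v)\,g(v-k)\,b_k(-v/\theta)\,dv .
\]
Expanding each $b_k$ in a Fourier series and using \eqref{e:biorth}, we find that this equals $\theta\,\tau(B)$.
\end{proof}

\begin{proposition}\label{p:idem}
Let $\omega$ be an irrational number with bounded partial quotients. There are idempotents $Q_n\in\OO_\omega$, $n\geq0$, and a constant $C$ such that $Q_0=1$ and, for all $n,n'\geq0$ and $\delta>0$,
\[
Q_nQ_{n'}=Q_{\max(n,n')},\qquad 0<\tau(Q_n)\leq2^{-n},\qquad\|Q_n\|_{(\delta)}\leq\exp\big(C(1+\delta^2)4^n\big).
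\]
\end{proposition}
\begin{proof}
Put $\theta_0\coloneqq\dist(\omega,\Z)$ and $\theta_{j+1}\coloneqq\dist(1/\theta_j,\Z)$. The continued fraction of $\theta_j$ is a tail of that of $\omega$, with its first entry possibly increased by $1$. Hence all $\theta_j$ lie in some interval $[\theta_*,1/2]$ with $\theta_*>0$.

Lemma~\ref{l:iota} provides homomorphisms $\iota_j\colon\OO_{\theta_{j+1}}\to\OO_{\theta_j}$. Set $E_0\coloneqq1$ and
\[
E_j\coloneqq\iota_0\circ\dots\circ\iota_{j-1}(1)\in\OO_{\theta_0}\cong\OO_\omega .
\]
Then $E_jE_{j'}=E_{\max(j,j')}$, and $E_j$ has trace $t_j\coloneqq\theta_0\cdots\theta_{j-1}$. Since $t_{i+1}\leq t_i/2$, we get
\[
\log\|E_j\|_{(\delta)}\leq C\sum_{i<j}\big(1+\delta^2t_i^{-2}\big)\leq C(1+\delta^2)\,t_j^{-2}.
\]
Let $Q_n\coloneqq E_j$, where $j$ is the smallest index with $t_j\leq2^{-n}$. Then $t_j\geq\theta_*2^{-n}$, and the assertions follow.
\end{proof}

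\subsection{The counterexample}
\begin{proof}[Proof of Theorem~\ref{t:three}]
Write $\Omega=\diag(\omega_1,\dots,\omega_d)$ and identify $\ell^2(\Z^d)$ with $\ell^2(\Z)^{\otimes d}$. Let $P_n$ be the tensor product of the idempotents $Q_n$ associated with $\omega_1,\dots,\omega_d$ by Proposition~\ref{p:idem}. Then $P_0=1$, and there is $A>0$, depending on $\Omega$ and $\delta$, such that
\begin{equation}\label{e:Pn}
P_nP_{n'}=P_{\max(n,n')},\qquad0<\tau(P_n)\leq2^{-dn},\qquad\|P_n\|_{(\delta)}\leq\exp(A4^n).
\end{equation}
The differences $\Pi_n\coloneqq P_n-P_{n+1}$ are mutually orthogonal idempotents. Put
\[
\varepsilon_n\coloneqq\exp(-5A4^n),\qquad T\coloneqq\sum_{n\geq0}\varepsilon_n\Pi_n,\qquad H\coloneqq T^*T .
\]
The series converges in the norm $\|\cdot\|_{(\delta)}$. Thus $H\geq0$ is self-adjoint and analytic on the strip of width $\delta$. In what follows, $|y|<\delta$ and the constants do not depend on $y$.

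(1) The traces $\tau(P_n)$ are positive and tend to $0$, so $\Pi_n\neq0$ for infinitely many $n$. For such $n$ and $\xi$ in the range of $\Pi_n$, we have $\langle H\xi,\xi\rangle=\varepsilon_n^2\|\xi\|^2$. Hence $H$ is not invertible.

(2) Since $d\geq3$, the series
\[
\ell\coloneqq\sum_{n\geq0}\tau(\Pi_n)\log\varepsilon_n
\]
converges: its terms are $O(4^n2^{-dn})$. Consider the operators
\[
T_N\coloneqq\sum_{n<N}\varepsilon_n\Pi_n+\varepsilon_NP_N=\exp\Big(\sum_{n<N}(\log\varepsilon_n)\Pi_n+(\log\varepsilon_N)P_N\Big).
\]
By (d-2), the function $L_{T_N}$ is constant, and its value tends to $\ell$ as $N\to\infty$. We have $\|T_N-T\|_{(\delta)}\to0$, so upper semicontinuity gives $L_T(y)\geq\ell$.

For the reverse inequality, note that
\[
S_N\coloneqq T_N^{-1}T=1-P_N+\varepsilon_N^{-1}TP_N .
\]
The operator $S_N(iy)$ is the identity on $\ker P_N(iy)$, and its norm is at most $\exp(C4^N)$. By (d-4),
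\[
\log\det S_N(iy)\leq C4^N\tau(P_N)\longrightarrow0 .
\]
Multiplicativity now gives $L_T(y)\leq\ell$. Thus $L_T\equiv\ell$. Since $H(iy)=T(-iy)^*\,T(iy)$, we conclude that $L_H\equiv2\ell$.

(3) The operator $Y_N\coloneqq\sum_{n<N}\varepsilon_n^{-1}\Pi_n$ satisfies $Y_NT=1-P_N$ and $\|Y_N\|_{(\delta)}\leq\exp(C4^N)$. Therefore
\[
\|T(iy)\xi\|\geq\exp(-C4^N)\,\|\xi\|\qquad\text{for }\xi\in\ker P_N(iy).
\]
By (d-4), we have $t_T(s,y)\leq2^{-dN}$ whenever $s>C4^N$. This means that $t_T(s,y)=O(s^{-d/2})$. Finally, (d-3) gives $t_H(2s,y)\leq t_T(s,y)+t_T(s,-y)$.
\end{proof}

\section{Concluding remarks}

\subsection{Discontinuity of the exponent}
On $\Z$, the Lyapunov exponent of an analytic Schr\"odinger operator is continuous at irrational frequencies \cite{BJ}. In the setting of Theorem~\ref{t:three}, the exponent $L_H(0)$ is not a continuous function of the analytic operator $H$. Indeed, put
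\[
T_N'\coloneqq\sum_{n<N}\varepsilon_n\Pi_n+e^{-1/\tau(P_N)}P_N .
\]
Since $1/\tau(P_N)\geq8^N$, it follows from \eqref{e:Pn} that $\|T'_N-T\|_{(\delta)}\to0$. The self-adjoint invertible operators $(T'_N)^*T'_N$ thus converge to $H$ in the analytic norm. By (d-2), their exponents converge to $2\ell-2$, whereas $L_H\equiv2\ell$.

\subsection{Expansive actions of the Heisenberg group}
Let $\Gamma$ be the discrete Heisenberg group and let $f\in\Z[\Gamma]$. The principal algebraic action defined by $f$ is expansive if and only if $f$ is invertible in $\ell^1(\Gamma)$ \cite[Theorem~3.2]{DS}. This holds if and only if the image $f_\theta$ of $f$ in the rotation algebra of angle $\theta$ is invertible for every $\theta\in\T$ (see \cite{GSV}). Each $f_\theta$ is a quasi-periodic operator with $b=d=1$. By Examples~\ref{ex:dim}.(1) and Theorem~\ref{t:general}, the action is therefore expansive exactly when every $f_\theta$ is regular.

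\subsection{Cases left open}
On $\Z^2$, our unconditional result requires arithmetic dimension at most $2$. For almost every $2\times2$ frequency matrix, we obtain the criterion only under the additional assumption that $t_H(s,y)=O(s^{-p})$ for some $p>1$, uniformly for $y$ near $0$ (Examples~\ref{ex:dim}.(3)). We do not know whether this assumption can be removed.

The operator of Theorem~\ref{t:three} has hopping of infinite range that depends on the phase. We do not know whether the criterion can fail on $\Z^d$, $d\geq3$, for operators of finite range, and in particular for Schr\"odinger operators.

\end{document}
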